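\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\df}{\operatorname{df}}

\begin{document}

\title[Rational curves through many points]
{Smooth rational curves through many points over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper is about the size that a finite field must have before a
given set of points on a variety can be joined by a smooth rational
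curve.

Let $X$ be a smooth, projective, separably rationally connected (SRC)
variety of dimension $\geq3$ over a finite field $k$, and let
$S\subset X$ be a smooth zero--dimensional subscheme. Koll\'ar and
Szab\'o \cite[Thm.~2]{KS} prove that $S$ lies on a smooth rational curve
once $|k|>\Phi(\deg X,\dim X,\deg S)$. Their $\Phi$ is very large, and
they leave its true size open. Since $\PP^1(k)$ has $|k|+1$ elements,
the best that one can hope for is the condition $|k|\geq\deg S-1$.
We show that this hope is realized for most Fano complete
intersections in large characteristic.

\begin{defn}
Let $X\subset\PP^n$ be a smooth complete intersection of $c\geq1$
hypersurfaces $F_a=0$ of degrees $\delta_a\geq2$. Its {\it index} is
$\iota=n+1-\sum\delta_a$. We write $\nu=\dim X$ and $F=(F_1,\dots,F_c)$.
\end{defn}

A hypersurface has index $\geq3$ when its degree is at most $n-2$.
If $\iota\geq3$, then $\nu\geq4$ unless $X$ is a quadric threefold.

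\begin{thm}\label{main}
There is a function $p_0(n)$ with the following property.

Let $k$ be a finite field of characteristic $>p_0(n)$, let
$X\subset\PP^n_k$ be any smooth complete intersection of index $\geq3$
and dimension $\geq4$, and let $S\subset X$ be a smooth
zero--dimensional subscheme. If
$$
|k|\geq\deg S-1,
$$
then $S$ is contained in a smooth rational curve on $X$ defined over $k$.
\end{thm}

\begin{rem}
(1) The bound is sharp for every such $X$ and $k$: take for $S$ any
$|k|+2$ rational points.

(2) The field may be a prime field, and $X$ need not be general.
Our proof gives no explicit value of $p_0(n)$.
\end{rem}

For arbitrary SRC varieties we fall short of a linear bound. A much
easier argument gives a single exponential, in every characteristic.

\begin{thm}\label{general}
In \cite[Thm.~2]{KS} one can take $\Phi=\Phi_0^{\deg S+1}$, where
$\Phi_0$ depends only on $\deg X$ and $\dim X$.
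\end{thm}

Theorem \ref{main} is a special case of the next result, in which one
also prescribes the parametrization, jets and the degree.

\begin{thm}\label{embed}
There are constants $p_0,c_0$, depending only on $n$, with the following
property. Let $k$ be a finite field of characteristic $>p_0$ and
$X\subset\PP^n_k$ a smooth complete intersection of index $\geq3$.
Let $T\subset\PP^1_k$ be a zero--dimensional subscheme. Then every
closed embedding $T\to X$ extends to a closed embedding $\PP^1_k\to X$
of degree $d$, for each $d$ with
$$
c_0(\deg T+1)\leq d\leq |k|^{\nu-2}/c_0 .
$$
\end{thm}

There are two further consequences of the method, with $X$ and $k$ as
in (\ref{embed}). If singular curves are allowed, the dependence on
$\deg S$ disappears. This answers \cite[Question~12]{KS} for these $X$
and the curve $\PP^1$.

\begin{cor}\label{extend}
Every morphism $T\to X$ from a zero--dimensional subscheme
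$T\subset\PP^1_k$ extends to a morphism $\PP^1_k\to X$ of degree at most
$c_0(\deg T+1)$.
\end{cor}

The second is a case of the irreducibility expected in
\cite[Rem.~18]{KS}.

\begin{cor}\label{irred}
There is a dense open set $X^0\subset X$ such that, if $S$ meets $X^0$ and
$d\geq c_0(\deg S+1)$, then the space of smooth rational curves of degree
$d$ containing $S$ is geometrically irreducible.
\end{cor}

For cubic hypersurfaces and $|k|\geq8$, Koll\'ar \cite{Ko08} extends
every map $\PP^1(k)\to X(k)$ to a morphism. Hu \cite{Hu} has versions of
the theorem of \cite{KS} for fibrations. The circle method gives weak
approximation over $k(t)$ when $n$ is exponentially large in the degrees
\cite{Lee,BVY}, and Hase-Liu \cite{HL} has recently made it work for
hypersurfaces in quadratically many variables. To reach (\ref{main}) one
needs more than weak approximation. The count of curves of degree $d$
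must be uniform in a set of conditions whose size is proportional to $d$,
and the singular curves must then be removed.

We use the cohomological form of the circle method introduced by
Browning and Sawin \cite{BS}. Other borrowed ideas are credited in
(\ref{sieve}) and (\ref{steps}).

\begin{say}[Open problems]
The natural conjecture is that (\ref{main}) holds for every SRC variety
of dimension $\geq3$, once $|k|$ exceeds a function of $\deg X$ and
$\dim X$. We cannot prove this even for hypersurfaces of index 1 or 2,
or in small characteristic. The counting formula below is false for
index 2. On a cubic threefold, for instance, the covers of the lines
through a general point form extra components of the expected dimension.
\end{say}

\begin{say}[Notation]
Until (\ref{general.pf}), $X$ is a smooth complete intersection of index
$\geq3$. All implied constants, and all constants denoted by $\epsilon$,
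depend only on $n$. We put $q=|k|$. A closed point $v\in\PP^1_k$ has
residue field $k_v$ with $q_v$ elements. Let
$\hat X\subset\A^{n+1}\setminus0$ be the punctured cone over $X$, and set
$$
1+\theta_v=q_v^{-\nu-1}|\hat X(k_v)|,\qquad
\sigma_v=\frac{1+\theta_v}{1-q_v^{-\iota}}.
$$
By Deligne's theorem \cite{De}, $\theta_v=O(q_v^{-\nu/2})$. As $\nu\geq3$,
the product of the $\sigma_v$ over any set of closed points is
$1+O(q^{-1/2})$.

Let $T\subset\PP^1_k$ have degree $m$. We call
$\xi\in H^0(T,\cO(d))^{n+1}$ {\it admissible} if its coordinates have no
common zero, $F(\xi)=0$, and $T$ has a geometric point $o$ of
multiplicity one with $\xi(o)\in X^0$. Here $X^0$ is the dense open set
constructed in (\ref{dim.p}). Put
$$
Z(\xi)=\{f\in H^0(\PP^1,\cO(d))^{n+1}: F(f)=0,\ f|_T=\xi\}.
$$
Its expected dimension is $\Delta=\iota d+(\nu+1)(1-m)$.
\end{say}

Everything rests on the following uniform count.

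\begin{thm}\label{count}
There is an $\epsilon>0$ such that, if the characteristic is large in
terms of $n$, $\xi$ is admissible and $m\leq\epsilon d$, then
$$
\Bigl|\,q^{-\Delta}|Z(\xi)(k)|-\prod_{v\notin T}\sigma_v\Bigr|
\leq q^{-\epsilon d}.
$$
\end{thm}

All components of $Z(\xi)$ have dimension $\geq\Delta$. Applying the
theorem over the finite extensions of $k$, we see that $Z(\xi)$ is
geometrically irreducible of dimension $\Delta$.

\begin{say}[Proof of (\ref{count}) $\Rightarrow$ (\ref{embed})]\label{sieve}
As in Poonen's sieve \cite{Po}, closed points of small and of large
degree are treated separately.

First add to $T$ two closed points, of degrees $\deg T+1$ and
$\deg T+2$, and map them isomorphically to closed points of $X^0$. Such
points exist because $X\setminus X^0$ has bounded degree. Let $m$ be the
new degree of $T$, lift the embedding to an admissible $\xi$, and put
$Z=Z(\xi)$ and $b=\lfloor\epsilon d/4\rfloor$. By taking $c_0$ large we
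make $m/b$ as small as we wish.

Choose $f\in Z(k)$ uniformly at random. Let $T'$ be an effective divisor
of degree $\leq2b$ which misses one of the two new points. By
(\ref{count}), any given admissible extension of $\xi$ to $T+T'$ occurs
with probability
$$
q^{-(\nu+1)\deg T'}
\Bigl(\prod_{v\in T',\,v\notin T}\sigma_v^{-1}+O(q^{-\epsilon d})\Bigr).
$$
For a closed point $v$ of degree $\leq b$ this gives the following
probabilities.
\begin{enumerate}
\item $f(v)=0$: at most $q_v^{-\iota}+O(q^{-\epsilon d})$.
\item $f(v)\neq0$ and $f$ is ramified at $v$: $O(q_v^{-\nu})$.
\item $f(v)\neq0$ and the image of $v$ has degree $<\deg v$:
$O(q_v^{-\nu/2})$.
\item $f$ is nonzero at $v$ and at another point of the same degree, and
the two have the same image: $O(q_v^{1-\nu}\deg v)$.
\end{enumerate}
The sum over all these $v$ is $O(q^{-1/2})$.

Next, consider the $f$ whose coordinates have a greatest common divisor
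$h$ of degree $i>b$. There are at most $2q^i$ choices of $h$ up to
scalars. By (\ref{bad}) and B\'ezout's theorem, there are at most
$\exp(O(d))q^{\iota(d-i)+1}$ choices of $f/h$. So this has probability
at most $\exp(O(d))q^{O(m)-2b}$, which is small.

Suppose that $f$ avoids all these events and is not an embedding. It is
a morphism of degree $d$, and it is ramified or not injective at a point
of degree $>b$, hence at more than $b$ geometric points. From these,
discard the points of $T\cup\{\infty\}$, and then the at most $m+1$ points
which this leaves alone in their fibres. The remaining points supply
$e=\lfloor b/4\rfloor$ disjoint subschemes
$D_1,\dots,D_e\subset\A^1\setminus T$ of length 2 on which the morphism
$f$ is constant.

View $D_i$ as a monic quadratic polynomial, and let
$I\subset Z\times(\A^2)^e$ be the variety of all such $(f,D_1,\dots,D_e)$
with $f$ free of base points. Being constant on $D_i$ is a condition of
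codimension $\nu$ on $f|_{D_i}\in\hat X(D_i)$. The dimension statement
after (\ref{count}), applied to $T+\sum D_i$, therefore gives
$$
\dim I\leq\Delta-(\nu-2)e.
$$
The variety $I$ is open in the zero set of $O(d)$ equations. Each has
degree $\leq n$ in $f$, and involves at most one $D_i$, in which it has
degree $\leq2d$. In a product of projective spaces, an intersection of
divisors $H_i$ has at most $\deg\prod(1+H_i)$ isolated points; to see
this, intersect with one divisor at a time. So any section of $I$ by
linear equations in $f$ has at most $\exp(O(d))d^{2e}$ isolated points.

Over a birational $f$ in the image of $I$, the fibre is finite and has at
least $e!$ points. Hence these $f$ lie on a variety of dimension
$\leq\Delta-(\nu-2)e$ whose components have total degree at most
$\exp(O(d))d^{2e}/e!\leq\exp(O(d))d^e$. An affine variety of dimension
$i$ has at most $q^i$ times its degree many $k$-points. So these $f$
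have probability at most
\begin{equation}\label{large}
\exp(O(d))\,(d/q^{\nu-2})^e .
\end{equation}
If $f$ is not birational onto its image, the $D$ on which it is constant
contain a curve in $\A^2$. For the finitely many such $f\in Z(k)$ we may
therefore restrict each $D_i$ to a general line over $\bar k$. The
fibres become finite, the dimension is at most $\Delta-(\nu-1)e$, and
the bound for isolated points is $\exp(O(d))d^e$. So (\ref{large}) holds
for them too.

Since $e$ is proportional to $d$, the quantity (\ref{large}) is small
when $c_0$ is large. Thus most $f\in Z(k)$ are embeddings.\qed
\end{say}

\begin{say}[Main steps of the proof of (\ref{count})]\label{steps}\
\begin{enumerate}
\item Among the curves through a point of $X^0$, those which are not
very positive have large codimension (\ref{bad}). In characteristic 0 we
bound the Fujita invariants of the subvarieties that they sweep out, an
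idea of Lehmann, Riedl and Tanimoto \cite{LRT}. A form of Mori's bend and
break carries the estimate to all degrees in a fixed large characteristic.
\item We compute the major arcs in (\ref{major}).
\item We describe $Z(\xi)$ near solutions with few base points
(\ref{newton}). This adapts Drinfeld's use of Newton's method in his proof
of the Grinberg--Kazhdan theorem \cite{Dr}.
\item We bound the minor arcs by Artin's vanishing theorem in
(\ref{minor}). The compactification used there rescales $\PP^1$ at $o$,
so that all limit curves still pass through $\xi(o)$ and Step 1 applies
to them.
\end{enumerate}
\end{say}

\begin{say}[Step 1]
In this step the ground field is algebraically closed. Let
$$
\hat T=\ker\bigl(dF:\cO_X(1)^{n+1}\to\textstyle\bigoplus\cO_X(\delta_a)\bigr).
$$
This is an extension of $T_X$ by $\cO_X$, with determinant $\cO(\iota)$.
Both $\hat T^\vee(1)$ and $\hat T(n)$ are globally generated, the second
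because $\hat T=\wedge^\nu\hat T^\vee\otimes\cO(\iota)$. For a morphism
$f:\PP^1\to X$ let $\mu(f)$ be the least degree of a summand of
$f^*\hat T$. Thus $\mu(f)\geq-n\deg f$.

For $x\in X$ choose a lift $\hat x\in\hat X$. Let $Z_e(x)$ be the variety
of polynomial vectors $f=\hat xt^e+(\text{lower terms})$ with $F(f)=0$.
Those with coprime coordinates form the space $M_e(x)$ of morphisms of
degree $e$ with $\infty\mapsto x$. At a point with $\mu(f)\geq0$ it is
smooth of dimension $h^0(f^*\hat T(-1))=\iota e$. Each $f\in Z_e(x)$ is
uniquely $hf'$ with $h$ monic and $f'\in M_{e-\deg h}(x)$, and we set
$$
\mu(f)=\mu(f')-n\deg h.
$$
For an irreducible family $W$ we write $\mu(W)$ for the generic value.

Over $\mathbb C$ there is a countable union $\Sigma\subset X$ of proper
closed subsets with two properties. Rational curves not contained in
$\Sigma$ are free, and so have $\mu\geq0$. Every subvariety not contained
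in $\Sigma$ has a resolution whose normal sheaf is generically generated
by global sections. (Stratify the Hilbert scheme into families with
simultaneous resolutions and use generic smoothness.)

Write $H$ for any pull-back of the hyperplane class. Let $G$ be smooth
and projective, mapping generically finitely onto a subvariety of
codimension $i>0$ not contained in $\Sigma$. Taking the wedge product of
$\det T_G$ with $i$, respectively $i-1$, normal fields gives
\begin{equation}\label{normal}
H^0(G,K_G+\iota H)\neq0,\qquad H^0(G,\hat T^\vee(K_G+\iota H))\neq0.
\end{equation}
\end{say}

\begin{lem}\label{fujita}
Let $Y$ be a smooth complex projective variety with a reduced simple
normal crossing divisor $D$. Let $\phi:Y\to X$ be generically finite onto
its image, with $\phi(Y)\not\subset\Sigma$. Assume that $\phi(Y)\neq X$, or
that $H$ is trivial on $Y\setminus D$. Then
$K_Y+\frac13D+(\iota-\frac13)H$ is pseudo-effective.
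\end{lem}

\begin{proof}
Put $a=\iota-\frac13$ and suppose the contrary. By \cite[1.3.3]{BCHM}, a
minimal model program for this divisor ends in a Mori fibre space $Y'$.
We keep the names of divisors for their transforms. For general
hyperplane sections $H_1,\dots,H_\iota$, the pair
$(Y',\frac13D+\frac a\iota\sum H_i)$ is klt. In codimension 2 the
singularities of $Y'$ are quotients, and on a smooth local cover a klt
boundary has multiplicity $<2$. Since $a>2$, the map $\phi$ is defined on
$Y'$ outside a set of codimension $\geq3$.

Let $G$ be a very general fibre and $R=K_G+\iota H$. We claim that $R$ is
effective and that $\hat T^\vee(R+D)$ has a nonzero section on $G$ outside
codimension 2. If $\dim G<\nu$, apply (\ref{normal}) to a resolution.
Otherwise $G=Y'$ and $R$ is the ramification divisor. The trivialization
of $H$ then lifts $Y\setminus D$ to $\hat X$. Its differential
$T_Y(-\log D)\to\phi^*\hat T$ has generic corank one, and taking the wedge
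product with it gives the section.

On $G$ the classes $H,R,D$ are numerically proportional, and
$\frac13H-R-\frac13D$ is ample. Hence
$$
A=H-R-D=3(\tfrac13H-R-\tfrac13D)+2R
$$
is ample. If $G$ were a curve, then $\deg R\geq\iota\deg H-2\geq\deg H$,
which is impossible. So $G$ contains a general complete intersection
surface. This surface is klt, $\phi$ is a morphism on it, and
$\hat T^\vee(H-A)$ has a nonzero section on it. But there is an exact
sequence
$$
0\to\textstyle\bigoplus_i\cO((1-\delta_i)H-A)\to\cO(-A)^{n+1}
\to\hat T^\vee(H-A)\to0 .
$$
The middle term has no $H^0$, and the left term has no $H^1$ by the
Kawamata--Viehweg theorem \cite[2.70]{KM}. This is a contradiction.
\end{proof}

\begin{lem}\label{dim.0}
Put $\epsilon_1=1/(12n^2)$. Over $\mathbb C$, for $x\notin\Sigma$, every
irreducible $W\subset M_e(x)$ satisfies
\begin{equation}\label{ineq.0}
\dim W\leq(\iota-2\epsilon_1)e+\frac{\mu(W)}{2n}+1 .
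\end{equation}
\end{lem}

\begin{proof}
Write $\mu=\mu(W)\geq0$ and $a=\iota-\frac13$. We know that
$\dim W\leq\iota e$. It is enough to show that
$\dim W\leq ae+n(\mu+1)$, and then to average the two bounds, giving the
second one the weight $1/(2n^2)$.

Prescribe the values $f(t_i)\in\hat X$ at $\mu$ finite points. We get an
irreducible $W'\subset W$ with $\dim W'\geq\dim W-(\nu+1)\mu$. Its tangent
vectors are sections of $f^*\hat T(-\mu-1)$, so they lie in a proper
subbundle. The members of $W'$ are sections of a bundle over $\PP^1$
with fibre $\hat X$. By generic smoothness they sweep out a subvariety
$\cY_1$ of dimension $\leq\nu+1$.

If $\cY_1$ does not dominate $\PP^1\times X$, let $\cY$ be a resolution of
the closure of its image, and let $D=0$. If it does, let $\cY$ be a smooth
compactification of a resolution of $\cY_1$ which maps to $\PP^1\times X$
and has simple normal crossing boundary $D$. In both cases the general
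$f\in W'$ lifts to a section $\tilde f$ of $\cY\to\PP^1$ disjoint from $D$.
These sections cover $\cY$, so their normal bundles are globally
generated and $\dim W'\leq-K_{\cY/\PP^1}\cdot\tilde f+\nu$.

By (\ref{fujita}), for rational $a'>a$ the divisor
$K_{\cY/\PP^1}+\frac13D+a'H$ is big on the very general fibre. Direct
images of multiples of the relative log canonical class of a klt pair are
weakly positive \cite[4.13]{Ca}; on $\PP^1$ this means globally
generated. So a multiple of this divisor is effective. Thus
$-K_{\cY/\PP^1}\cdot\tilde f\leq ae$, as required.
\end{proof}

\begin{prop}\label{dim.p}
Assume that the characteristic is large in terms of $n$. There is a dense
open set $X^0\subset X$, defined over the same field as $X$ and with
complement of bounded degree, such that
$$
\dim W\leq(\iota-\epsilon_1)e+\frac{\mu(W)}{2n}+1
$$
for all $x\in X^0$, all $e\geq0$ and all irreducible $W\subset Z_e(x)$.
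\end{prop}

\begin{proof}
Put
$$
\df(W)=(\iota-\epsilon_1)e+\frac{\mu(W)}{2n}-\dim W,\qquad
\varphi(w)=\min\Bigl(\frac{\epsilon_1w}{n+1}-1,\ n\Bigr).
$$
Fix an integer $w_0$ with $\varphi(w_0)=n$, and put $e_0=w_0+n$. The pairs
$(X,x)$ form a scheme of finite type over $\mathbb Z$. On it, the validity
of (\ref{ineq.0}) for all $e\leq e_0$ and all $W\subset M_e(x)$ is a
constructible condition. Let $X^0$ be the interior of the set of $x$
satisfying it. By (\ref{dim.0}) it is dense in characteristic 0, hence
in all large characteristics.

We prove that $\df(W)\geq\varphi(\dim W)$, by induction on $e$. Put
$w=\dim W$. Suppose first that the general member is $hf'$ with
$\deg h>0$, and let $W'$ be the family of the $f'$. Then
$w\leq\dim W'+\deg h$ and $\df(W)\geq\df(W')+\deg h$, so induction
applies. Now let $W\subset M_e(x)$. If $e\leq e_0$, use (\ref{ineq.0}) and
$w\leq(n+1)e$. If $e>e_0$ and $w\leq2w_0+n$, then $\df(W)\geq2e-w\geq n$.

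It remains to show that $\df(W)\geq n$ when $w>2w_0+n$. We may enlarge $W$
so that it is stable under affine changes of $t$. Then $f(0)\in X^0$ for
general $f$. Fixing such a point $y=f(0)$, we get an irreducible
$W_1\subset W$ of dimension $w_1\geq w-n$, stable under scaling $t$. Write
its members as $f=\sum f_it^{e-i}$, with $f_e=\lambda\hat y$, and put
$f^\dagger=\lambda^{-1}t^ef(1/t)\in M_e(y)$.

Giving $f_i$ the weight $i$ makes $Z_e(x)$ and $Z_e(y)$ into affine cones.
Let $\Gamma$ be the closure of the set of pairs $([f],[f^\dagger])$ in the
product of their projectivizations. It has dimension $w_1-1$, and both
projections are generically finite. So the pull-backs $h_1,h_2$ of ample
classes are nef and big, and all their mixed top intersection numbers are
positive. Choose $a,b\geq w_0-1$ with $a+b=w_1-2$. The divisor $\lambda=0$
is a multiple of $h_1$, so it has a component $\Gamma'$ with
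$h_1^ah_2^b\cdot\Gamma'>0$. The two images of $\Gamma'$ have dimensions
$\geq a$ and $\geq b$. Take the cones over them and remove the largest
common power of $t$. We obtain $W^+\subset Z_{e^+}(x)$ and
$W^-\subset Z_{e^-}(y)$ with
$$
\dim W^\pm\geq w_0,\qquad \dim W^++\dim W^-\geq w-n .
$$

A general point of $\Gamma'$ is the limit of a point $f$ of $W_1$ over a
complete field with discrete valuation $v$. After scaling, the $f_i$ are
integral and reduce to the coefficients of a general $g^+\in W^+$. For
some $\gamma$, the $\lambda^{-1}\gamma^if_{e-i}$ are integral and reduce to
those of a general $g^-\in W^-$. As $v(\lambda)>0$, taking $i=e$ shows that
$v(\gamma)>0$. The index $e^+$ minimizes $v(f_i)$, and the index $e-e^-$
minimizes $v(f_i)-iv(\gamma)$. Hence $e^++e^-\leq e$. Both $e^\pm$ are
positive, so both are less than $e$.

After a finite extension, $f$ has a semistable model whose special fibre
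is a tree of rational curves $C_i$. Since $v(\gamma)>0$, we can arrange
that two distinct components carry the morphisms underlying $g^+$ and
$g^-$. Let $\mu_i$ be the value of $\mu$ on $C_i$. Twist $f^*\hat T$ by a
line bundle of degree $-\mu_i$ on each $C_i$, lowered by one on a single
component. The result has no $H^1$ on the special fibre. Therefore
$$
\mu(W)\geq\mu(f)\geq\textstyle\sum\mu_i
\geq\mu(W^+)+\mu(W^-)-n(e-e^+-e^-).
$$
So $\df(W)\geq\df(W^+)+\df(W^-)-n\geq n$, by induction.
\end{proof}

\begin{cor}\label{bad}
Let $x\in X^0$ and $\kappa,\lambda\geq0$. Then
$\dim Z_d(x)\leq\iota d+1$. The set of $hf'\in Z_d(x)$ with
$\deg h>\kappa$ or $\mu(f')<\lambda$ has dimension at most
$\max\bigl(\iota d-2\kappa,\ (\iota-\epsilon_1)d+\lambda+1\bigr)$.
\end{cor}

\begin{proof}
The part where $\mu(f')\geq0$ and $\deg h=i$ has dimension at most
$\iota(d-i)+i\leq\iota d-2i$. For the rest use (\ref{dim.p}).
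\end{proof}

\begin{say}[Step 2]\label{major}
We return to (\ref{count}). Put
$$
V=\{f\in H^0(\cO(d))^{n+1}:f|_T=\xi\},\qquad
E=\textstyle\bigoplus H^0(\cO(\delta_ad)(-T)).
$$
Their dimensions $N$ and $r$ satisfy $N-r=\Delta$, and $Z(\xi)$ is the
zero fibre of $F:V\to E$. We use $\ell$-adic cohomology over $\bar k$; all
functors are derived. Let $\mathcal L$ be the Artin--Schreier sheaf of the
function $\alpha(F(f))$ on $V\times E^*$. For a locally closed
$B\subset E^*$ put
$$
\mathsf H(B)=R\Gamma_c(V\times B,\mathcal L)[2N](N).
$$
The trace of Frobenius on $\mathsf H(E^*)$ is $q^{-\Delta}|Z(\xi)(k)|$.

For an effective divisor $D$ on $\PP^1$, let $E_D^*\subset E^*$ be the
annihilator of $\bigoplus H^0(\cO(\delta_ad)(-T-\delta_aD))$. The {\it major
arcs} and the {\it minor arcs} are
$$
A_j=\bigcup_{\deg D=j}E_D^*,\qquad U_j=E^*\setminus A_j .
$$
The set $A_j$ is closed, of dimension $O(j)$. We always assume that
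$m\leq d/4$ and $j\leq d/(4n)$. Then $E_D^*\cap E_{D'}^*=E^*_{\min(D,D')}$
for divisors of degree $\leq j$, and the jets of $f\in V$ which occur below
can be prescribed independently. We claim that
\begin{equation}\label{conv}
\mathsf H(A_j\setminus A_{j-1})\text{ is concentrated in degrees }\leq-j.
\end{equation}

Each $\alpha\in A_j\setminus A_{j-1}$ has a unique minimal divisor
$D=\sum e_tt$. Up to a universal homeomorphism, this gives a morphism to
$\operatorname{Sym}^j\PP^1$. By the K\"unneth formula, the fibre over $D$
contributes $\bigotimes_tS_{t,e_t}$, where
$S_{t,e}=\mathsf H(E^*_{et}\setminus E^*_{(e-1)t})$. The base has dimension
$j$, so it is enough to show that $S_{t,e}$ lies in degrees $\leq-3e$.

Let $V_e\subset V$ be the locus where each $F_a(f)$ vanishes on
$T+\delta_aet$. Then
$\mathsf H(E^*_{et})=R\Gamma_c(V_e)[2N-2e\sum\delta_a]$, up to a twist.
Where $V_e$ is cut out of a smooth $V_{e-1}$ transversally, the map to
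$\mathsf H(E^*_{(e-1)t})$ is the Gysin map. If $t\in T$, both are affine
spaces and $S_{t,e}=0$. If $t\notin T$, stratify $V$ by the order $i$ to
which $f$ vanishes at $t$, and divide $f$ by the $i$-th power of a local
parameter.

For $i<e-1$, the strata of $V_e$ and $V_{e-1}$ are iterated affine bundles
over $\hat X$, and the Gysin map is an isomorphism. For $i=e-1$ they are
iterated affine bundles over $\hat X$ and $\A^{n+1}\setminus0$. The
Lefschetz theorem gives $H^l(\hat X)=0$ for $0<l<\nu$, so this stratum
contributes in degrees $\leq-\nu-2\iota(e-1)$. The locus $i\geq e$
contributes in degrees $\leq-2\iota e$, by its dimension. This proves
(\ref{conv}).

The same stratification shows that at a closed point $v\notin T$ the
normalized number of points of $V_e$ is
$(1+\theta_v)\sum_{i<e}q_v^{-\iota i}+q_v^{-\iota e}$. Hence the trace
$\mathfrak S_j$ on $\mathsf H(A_j)$ is the sum of the coefficients of
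$z^0,\dots,z^j$ in
$$
\Pi(z)=\prod_{v\notin T}
\frac{1+\theta_vz^{\deg v}}{1-q_v^{-\iota}z^{\deg v}} .
$$
This product is $O(1)$ for $|z|\leq q^{1/4}$, so
\begin{equation}\label{tail}
\mathfrak S_j=\prod_{v\notin T}\sigma_v+O(q^{-j/4}).
\end{equation}

We also need to bound the number of Frobenius eigenvalues in
$\mathfrak S_j$. If a quantity takes the value $\sum c_i\lambda_i^l$ over
$\mathbb F_{q^l}$, with distinct $\lambda_i\neq0$, call $\sum|c_i|$ its
{\it norm}. This is submultiplicative. For points of a given degree,
$\theta_v$ has norm $O(1)$, and the number of such points outside $T$ has
norm $O(m)$, by M\"obius inversion. So the coefficient of $z^i$ in
$\log\Pi$ has norm at most $m\exp(O(i))$. Exponentiating this majorant, we
find that $\mathfrak S_j$ has norm $\exp(O(j+m))$.
\end{say}

\begin{say}[Step 3]
In this step and the next we work over $\bar k$ and omit Tate twists.
Choose the coordinate $t$ so that $o=\infty$. Let $R(t)$ be the monic
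equation of $T-o$, and choose $f_*\in V$. Its leading term is $\hat xt^d$
with $x\in X^0$, and we may assume that the zeroth coordinate of $\hat x$
is 1. Put $R_s=s^{m-1}R(t/s)$ and
$$
\tilde V=\{(s,f): f=s^df_*(t/s)+R_sg,\ \deg g\leq d-m\}\cong\A^{N+1}.
$$
Identify $E$ with the space of $c$-tuples of polynomials of degrees
$\leq\delta_ad-m$, and define
$$
\sigma:\tilde V\to E,\qquad \sigma(s,f)=F(f)/R_s .
$$
Scaling $t$ defines actions of $\Gm$ on $\tilde V$ and $E$ with positive
weights, $s$ having weight 1. The map $\sigma$ is equivariant and the
$A_j$ are invariant. The part $s\neq0$ of $\tilde V$ is $\Gm\times V$.

Let $\Omega$ be the complement of the fixed point in $\tilde V$, and let
$i:\tilde Z\to\Omega$ be the zero locus of $\sigma$. For every value of $s$,
including 0, the fibre of $\tilde Z$ lies in $Z_d(x)$.

Since $\hat X$ is smooth, there is a $\beta=O(1)$ such that all monomials
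of degree $\beta$ annihilate the cokernel of $dF$ modulo $F_1,\dots,F_c$.
Put $\kappa=\lfloor\epsilon_2d\rfloor$ and $\lambda=m+2\beta\kappa$. We take
$\epsilon_2$ and $m/d$ so small that $\lambda+1+2\kappa\leq\epsilon_1d$. Let
$\mathrm{Bad}\subset\tilde Z$ be the closure of the set where $f=hf'$ has
$\deg h>\kappa$ or $\mu(f')<\lambda$. By (\ref{bad}),
\begin{equation}\label{dims}
\dim\tilde Z\leq\iota d+2,\qquad
\dim\mathrm{Bad}\leq\iota d-2\kappa+1 .
\end{equation}

Let $\Lambda\cong\A^\kappa$ be the space of monic polynomials $P$ of degree
$\kappa$, and write $Q=P^\beta$. Let $E''$ be the space of $c$-tuples of
degrees $\leq\delta_ad-\lambda$, and $r''$ its dimension. Thus
$Q^2E''\subset E$. Set
$$
V'=\{(P,y)\in\Lambda\times\Omega:Q^2\mid\sigma(y)\},\qquad
\sigma''=\sigma/Q^2:V'\to E''.
$$
Inside the cone $\Lambda\times\tilde V$ all these equations are weighted
homogeneous, and $\sigma''=0$ defines $\Lambda\times\tilde Z$. Hence
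\begin{equation}\label{dimV}
\dim V'\leq\iota d+\kappa+r''+2 .
\end{equation}

Let $\Omega^0\subset\Omega\setminus\mathrm{Bad}$ be the open set where the
coordinates $f_0,\dots,f_n$ of $f$ have a greatest common divisor of degree
$\leq\kappa$. Put
$$
\hat\Omega=\{(s,f,a):(s,f)\in\Omega^0,\ a\in\bar k[t]^{n+1},\ \deg a\leq d,\
a\cdot f\in\Lambda\}.
$$
As $f_0$ is monic of degree $d$, the products $a\cdot f$ with
$\deg a\leq d$ are all the multiples of that divisor of degree $\leq2d$.
So $\tau:\hat\Omega\to\Omega^0$ is a bundle of affine spaces. Setting
$P=a\cdot f$ defines $\gamma:\hat\Omega\to\Lambda\times\Omega^0$. Let
$\hat Z=\tau^{-1}\tilde Z$ and $\hat V=\gamma^{-1}V'$.
\end{say}

\begin{lem}\label{newton}
\'Etale locally at each point of $\hat Z$, and compatibly with the
function $s$, the map $\sigma'':\hat V\to E''$ is the projection
$\hat Z\times E''\to E''$.
\end{lem}

\begin{proof}
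Expanding $Q=(a\cdot f)^\beta$, we find matrices $b,b_1,\dots,b_c$ of
polynomials in $t$, regular on $\hat\Omega$, such that
\begin{equation}\label{null}
Q\cdot\mathrm{Id}=dF_f\,b+\textstyle\sum_iF_i(f)\,b_i .
\end{equation}
Fix $z_0\in\hat Z$, with $f=hf'$ there, and let $g\in E''$. The rational
vector $bg/Q$ is sent to $g$ by $dF_f$. Since $dF$ has rank $c$ at $\hat x$,
so is some rational vector of degree $\leq d-\lambda$. Their difference is
a rational section of the kernel of $dF_f$ on $\cO(d-\lambda)^{n+1}$. This
kernel is $f'^*\hat T(\deg h-\lambda)$, which has no $H^1$. So the polar part
of the difference at $\infty$ is that of a polynomial vector in the kernel.
It follows that there is a polynomial vector $u_g$ of degree
$\leq d-\lambda$ such that
$$
w_g=(bg\bmod Q)+Qu_g
$$
satisfies $dF_f(w_g)=Qg$ at $z_0$. Choose $u_g$ linearly in $g$, and use the
same formula, with the same $u_g$, at all points of $\hat\Omega$.

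Put $f^+=f+R_sQw_g$. Then $(s,f^+)\in\tilde V$, and $a\cdot f^+=P(1+\eta)$ for
a polynomial $\eta$ which vanishes when $g=0$. Near $(z_0,0)$, the element
$1+\eta$ is invertible modulo the monic polynomial $f_0^+$. For $i\geq1$
let $a_i^+$ be the polynomial of degree $\leq d$ which is congruent to
$a_i/(1+\eta)$ modulo $f_0^+$ and has the same coefficient of $t^d$ as $a_i$.
There is then a unique $a_0^+$, of degree $\leq d$, with $a^+\cdot f^+=P$.
Near $(z_0,0)$ we have obtained a morphism
$$
\Psi:\hat\Omega\times E''\to\hat\Omega,\qquad
(s,f,a,g)\mapsto(s,f^+,a^+),
$$
which preserves $s$ and $P$ and is the identity for $g=0$. By Taylor's
formula and (\ref{null}),
$$
\sigma\circ\Psi\equiv(1+Q\Theta)\sigma\pmod{Q^2}
$$
for some polynomial matrix $\Theta$. So $\Psi^{-1}\hat V=\hat V\times E''$.
Moreover, the derivative of $\sigma\circ\Psi$ at $(z_0,0)$ in the direction
$g$ is $Q^2g$.

Extend $\sigma''$ to $\hat\Omega$ as the quotient in the division of $\sigma$
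by $Q^2$. The last statement shows that its zero scheme $\Omega''$ is smooth
at $z_0$, and that $\Psi:\Omega''\times E''\to\hat\Omega$ is \'etale at
$(z_0,0)$. As $\Omega''\cap\hat V=\hat Z$, base change gives an \'etale map
$\Psi:\hat Z\times E''\to\hat V$. The self-map
$(\mathrm{pr}_1,\sigma''\circ\Psi)$ of $\hat Z\times E''$ is also \'etale at
$(z_0,0)$. These two maps prove the lemma.
\end{proof}

\begin{say}[Step 4]\label{minor}
Put $j'=\lfloor\epsilon_3\kappa\rfloor$ and $j=j'+\beta\kappa$. We show that, if
$\epsilon_3$ and $m/\kappa$ are small enough, then
\begin{equation}\label{zero}
\mathsf H(U_j)\to\mathsf H(U_{j'})\text{ is zero on cohomology in degrees }>-j'.
\end{equation}

We use three standard facts. Say that a complex $K$ has {\it perverse
degree $\leq b$} if $\dim\operatorname{supp}\mathcal H^lK\leq b-l$ for all $l$.
\begin{enumerate}
\item On a variety of dimension $w$, such a complex has no cohomology in
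degrees $>b+w$.
\item Direct images under affine morphisms preserve this condition (Artin's
theorem, \cite[4.1.1]{BBD}).
\item If $\Gm$ acts with positive weights on the fibres of a vector bundle
$\pi$ with zero section $0$, and $K$ is equivariant, then $\pi_*K=0^*K$ and
$\pi_!K=0^!K$ \cite[Lemma~6]{Br}.
\end{enumerate}

For an open set $U\subset E^*$, let $\cN_U$ be the direct image with compact
supports, from $E\times U$ to $E$, of the Artin--Schreier sheaf of the
pairing. Let $\cG_j$ be the complex on $\Omega$ obtained by restricting
$\sigma^*\cN_{U_j}$ to $s\neq0$ and extending by zero. Applying (3) to its
direct image on $\tilde V$ gives
$R\Gamma(\Omega,\cG_j)=R\Gamma_c(\Omega,\cG_j)[1]$. Hence, compatibly with the
maps between different $j$,
\begin{equation}\label{cone}
H^{2N+l}(\Omega,\cG_j)=\mathsf H^l(U_j)\oplus\mathsf H^{l-1}(U_j).
\end{equation}

Define $U''\subset E''^*$ in the same way as $U_{j'}\subset E^*$, and put
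$$
B=\{(P,\alpha)\in\Lambda\times E^*:\alpha(Q^2\,\cdot\,)\in U''\}.
$$
If $\alpha\in A_{j'}$ then $(P,\alpha)\notin B$. If $\alpha(Q^2\cdot)$ belongs
to a divisor $D$, then $\alpha$ belongs to $D+(Q=0)$, since $\delta_a\geq2$.
So $\Lambda\times U_j\subset B\subset\Lambda\times U_{j'}$. Using $B$ in place
of $U_j$, we obtain a complex $\cG$ on $\Lambda\times\Omega$, again zero over
$s=0$. Let $\rho$ be the projection to $\Omega$ and $\cF=\rho_*\cG$. The
inclusions give a factorization
$$
\cG_j\to\cF\to\rho_*\rho^*\cG_{j'}=\cG_{j'}.
$$
Integrating first along the fibres of $E^*\to E''^*$, we see that $\cG$ is
$$
\sigma''^*\cN_{U''}[-2(r-r'')]\quad\text{on }V'\cap\{s\neq0\},
$$
extended by zero.

{\it The map $i^!\cF\to i^!\cG_{j'}$ is zero outside $\mathrm{Bad}$.} Over
$\Omega^0$ we have $\tau_*\tau^*=\mathrm{id}$ and $\tau=\rho\gamma$. So
$\cF\to\cG_{j'}$ factors there through $\tau_*\gamma^*\cG$. As $i^!$ commutes
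with $\tau_*$, it is enough to show that the $!$-restriction of
$\gamma^*\cG$ to $\hat Z$ vanishes. By (\ref{newton}) we may compute it on
$\hat Z\times E''$. The complex $\cN_{U''}$ is equivariant under scalar
multiplication. So, by (3), each stalk is zero or a shift of
$R\Gamma_c(E'',\cN_{U''})$. The latter is zero too, because $0\notin U''$.

{\it Two vanishing statements.} The stalks of $\cN_{U''}$ lie in degrees
$\leq2r''$. Away from the origin they lie in degrees $O(j')$, since the
integral over all of $E''^*$ vanishes there and the complement of $U''$ has
dimension $O(j')$. By (\ref{dims}) and (\ref{dimV}) there is a number
$$
b=\iota d+2r+\kappa+O(j')
$$
such that $\cG$ has perverse degree $\leq b$ on $\Lambda\times\tilde Z$, and
$\leq b-r''$ on its complement in $V'$. This complement is the union of the
$r''$ affine open sets where one coordinate of $\sigma''$ is nonzero. By (2)
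and the Mayer--Vietoris spectral sequence,
$$
H^l(\Omega\setminus\tilde Z,\cF)=0\quad\text{for }l>b.
$$
For the same reason the $!$-restriction of $\cG$ to $\Lambda\times\tilde Z$
has perverse degree $\leq b$. Since $\rho$ is affine, so has $i^!\cF$. By (1)
and (\ref{dims}),
$$
H^l(\mathrm{Bad},i^!\cF|_{\mathrm{Bad}})=0\quad\text{for }
l>b+\iota d-2\kappa+1=2N-\kappa+O(j'+m).
$$
If $\epsilon_3$ and $m/\kappa$ are small, both statements hold for all
$l>2N-j'$.

For such $l$, every class in $H^l(\Omega,\cF)$ comes from
$H^l(\tilde Z,i^!\cF)$, and in turn from the extension by zero of
$i^!\cF|_{\tilde Z\setminus\mathrm{Bad}}$. So it maps to zero in
$H^l(\Omega,\cG_{j'})$. With (\ref{cone}), this proves (\ref{zero}).
\end{say}

\begin{say}[End of the proof of (\ref{count})]
The cone of the map in (\ref{zero}) is $\mathsf H(A_j\setminus A_{j'})$. By
(\ref{conv}) the map is surjective in degrees $>-j'$. Therefore
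$\mathsf H(U_{j'})$ lies in degrees $\leq-j'$, and by \cite{De} its Frobenius
eigenvalues have absolute value $\leq q^{-j'/2}$.

Its trace is $q^{-\Delta}|Z(\xi)(k)|-\mathfrak S_{j'}$. By
\cite[Thm.~12]{Ka}, the Artin--Schreier sheaf of a polynomial of bounded
degree on $\A^{N+r}$ has total Betti number $\exp(O(N+r))$. So the first term
has norm $\exp(O(d))$, and so has the second by (\ref{major}). Together with
(\ref{tail}) this gives
$$
\Bigl|q^{-\Delta}|Z(\xi)(k)|-\prod_{v\notin T}\sigma_v\Bigr|
\leq\exp(O(d))\,q^{-j'/4}.
$$
Here $j'$ is proportional to $d$ and $q$ is large, so the theorem
follows.\qed
\end{say}

\begin{say}[Proof of (\ref{main}), (\ref{extend}) and (\ref{irred})]
For $q\geq3$, the line $\PP^1_k$ has at least $q+1$ geometric points of each
degree. So $S$ embeds in $\PP^1_k$ if $\deg S\leq q+1$. If $\nu\geq4$ and $q$
is large, the range of degrees in (\ref{embed}) is not empty. This proves
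(\ref{main}).

For (\ref{extend}), add to $T$ a closed point of degree $\deg T+1$ and map it
to $X^0$. Lift the morphism to an admissible $\xi$. By (\ref{count}) there is
an $f\in Z(\xi)(k)$ with $d=O(\deg T+1)$. Its base points lie outside $T$,
and we divide them out.

For (\ref{irred}), consider the pairs consisting of an embedding of
$S_{\bar k}$ in $\PP^1$ and a lift $\xi$. They form an irreducible variety.
Over it the $Z(\xi)$ are irreducible of dimension $\Delta$, and their total
space is cut out by $r$ equations in a bundle of affine $N$-spaces. So the
total space is irreducible. The embeddings form an open subset, which is not
empty by (\ref{embed}) over a large extension of $k$. This subset maps onto
the space in question.\qed
\end{say}

\begin{say}[Proof of (\ref{general})]\label{general.pf}
Here the constants depend on $\deg X$ and $\dim X$. We may assume that
$m=\deg S\geq1$. Choose $x\in X(k)\setminus S$ and identify $S$ with some
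$T\subset\PP^1_k$. Apply \cite[Thm.~16]{KS} and the Lang--Weil argument of
\cite[21]{KS} to pairs of points. For each closed point $P\in S$ we get a
curve $g_P:\PP^1\to X$ over $k(P)$ which joins $x$ to $P$, has degree $O(1)$,
and has $g_P^*T_X(-2)$ ample.

Blow up $T\times\{0\}$ in $\PP^1\times\A^1$. The central fibre is a comb. Map
its handle to $x$ and its teeth by the $g_P$, so that the transform of
$T\times\A^1$ goes to $S$. On this comb $H^1(T_X(-3T))=0$. So the comb is a
$k$-point at which the scheme of maps extending $T\cong S$ is smooth over
$\A^1$. The component through it is geometrically irreducible. Over $\Gm$ it
is $W\times\Gm$, where $W$ is a component of the space of extensions
$\PP^1\to X$ of some degree $d=O(m)$. By semicontinuity and
\cite[II.3.14]{Ko96}, the general member of $W$ is an embedding.

We may assume that $X$ spans its ambient space, which then has bounded
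dimension, and $X$ is cut out by equations of bounded degree. In terms of the
$O(m)$ coefficients of $f$, the cone over $W$ is open in a component of a set
defined by equations of bounded degree. So it has degree $\exp(O(m))$. The
$f$ which have a base point or fail to be an embedding form the projection of
a subset of its product with $\operatorname{Sym}^2\PP^1$, given by equations
of degree $O(d)$, boundedly many on each chart. They therefore also lie on a
proper subvariety of degree $\exp(O(m))$. The error in the Lang--Weil
estimate is polynomial in the degree and the dimension
\cite[Thm.~7.1]{CM}. Hence $W(k)$ contains an embedding as soon as
$q>\exp(O(m))$.\qed
\end{say}

\end{document}
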